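\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage{tikz}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Heegaard splittings with stable genus $p+q-2$]{Unoriented Heegaard splittings with stable genus $p+q-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $p,q\geq 3$ we construct a closed hyperbolic 3-manifold with Heegaard surfaces of genus $p$ and $q$ whose smallest common stabilization has genus exactly $p+q-2$, even though isotopies are allowed to exchange the handlebodies. For two surfaces of genus $g$, this raises the largest known stable genus from $\frac32 g$ to $2g-2$.
\end{abstract}

\maketitle

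\section{Introduction}

Let $M$ be a closed, connected, orientable 3-manifold. A \textit{Heegaard splitting} $(\Sigma,H^-,H^+)$ of $M$ consists of two handlebodies that cover $M$ and meet exactly in their common boundary $\Sigma$. In this paper an \textit{isotopy} of splittings is an ambient isotopy of the surfaces, so it is free to exchange the handlebodies. This is the \textit{unoriented} notion of equivalence. In the \textit{oriented} notion, the order of the handlebodies must be preserved.

To \textit{stabilize} a splitting is to add unknotted handles to its surface. By the theorem of Reidemeister~\cite{reid} and Singer~\cite{sing}, any two splittings of $M$ become isotopic after each has been stabilized enough times. The lowest genus at which this happens is their \textit{stable genus}. Our result is the following:

\begin{Thm}
\label{mainthm}
For all $p,q\geq 3$, there is a closed hyperbolic 3-manifold with Heegaard splittings of genus $p$ and $q$ whose stable genus is exactly $p+q-2$. The manifold can be taken to be an integral homology sphere obtained by Dehn surgery on a knot in $S^3$.
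\end{Thm}

The proof is completed in Section~\ref{proofsect}. Taking $p=q$ gives:

\begin{Coro}
For every $g\geq 3$, some closed hyperbolic 3-manifold has two genus $g$ Heegaard surfaces that must each be stabilized $g-2$ times before they become isotopic.
\end{Coro}

The closest earlier results are those of Johnson and Takao. For $k\geq 2$, Johnson~\cite{j:lower} found toroidal manifolds with splittings of genus $2k$ and $2k-1$ and stable genus $3k-1$. Takao~\cite{takao} found reducible manifolds with two splittings of genus $2k$ and stable genus $3k$. Bachman~\cite{bachman} obtained closed examples of about the same size by another method. As far as we know, these have remained the best unoriented examples in closed manifolds. For the same initial genera, Theorem~\ref{mainthm} gives $4k-3$ and $4k-2$. These equal the earlier values when $k=2$ and exceed them for every $k>2$.

More was known in the oriented setting. Hass, Thompson and Thurston~\cite{htt} found genus $g$ splittings whose handlebodies cannot be exchanged by an isotopy until the genus reaches $2g$; see also~\cite{bachman,j:flip}. In those examples the two surfaces are equal, so nothing survives when the order is forgotten. Mossessian~\cite{moss} has related examples in knot exteriors, where the boundary distinguishes the two sides. Theorem~\ref{mainthm} shows that, to within two stabilizations, the same growth occurs in closed manifolds with no ordering at all.

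In the other direction, Rubinstein and Scharlemann~\cite{rs} proved a linear upper bound for non-Haken manifolds, and a preprint of Johnson~\cite{j:upper} gives the bound $\frac32p+2q-1$ in general, where $p\geq q$. We know of no pair, oriented or not, with stable genus above $p+q$. Our examples fall two short of that value. We do not decide whether $p+q-1$ or $p+q$ is attained by unoriented pairs of large genus, or whether $p+q$ is always an upper bound.

The examples come from a knot that passes twice through a grid of long twisted regions, once row by row and once column by column. The two splittings sweep across the grid in the two coordinate directions. We show that a homotopy from one sweep-out to the other, in either direction, contains a surface that cuts every row and every column, and that such a surface has large genus. The use of harmonic maps and long product regions to control families of surfaces is taken from~\cite{htt}. Our labels are a version of Johnson's ``mostly above'' and ``mostly below''~\cite{j:flip,j:lower}, and the hyperbolic blocks are those of Costantino and Thurston~\cite{ct}. The new ingredients are the grid and the count in Section~\ref{countsect}.

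\section{Diagrams and circle bundles}
\label{diagramsect}

Fix $p,q\geq 3$ and put $a=p-1$, $b=q-1$. Regard $S^2$ as two copies of the square $[0,1]^2$, the \textit{front} and the \textit{back}, glued along their boundaries. The coordinates $x,y$ are then functions on $S^2$ whose level sets at values in $(0,1)$ are circles. Choose numbers
$$\tfrac14=x_1<x_2<\dots<x_{2b}=\tfrac34,\qquad \tfrac14=y_1<y_2<\dots<y_{2a}=\tfrac34 .$$
On the front, draw the following segments of positive slope:
\begin{itemize}
\item \textit{row} $i$, from $(0,y_{2i-1})$ to $(1,y_{2i})$, for $1\leq i\leq a$;
\item \textit{column} $j$, from $(x_{2j-1},0)$ to $(x_{2j},1)$, for $1\leq j\leq b$.
\end{itemize}
On the back, draw the following $a+b$ segments of negative slope:
\begin{itemize}
\item from $(1,y_{2i})$ to $(0,y_{2i+1})$, for $1\leq i<a$;
\item from $(x_{2j},1)$ to $(x_{2j+1},0)$, for $1\leq j<b$;
\item from $(0,y_1)$ to $(x_1,0)$, and from $(1,y_{2a})$ to $(x_{2b},1)$.
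\end{itemize}
The union is a single closed curve, shown in Figure~\ref{gridfig}. Starting from $(0,y_1)$, it runs along rows $1,\dots,a$ from left to right and then along columns $b,\dots,1$ from top to bottom. Each row crosses each column once, and all crossings, front and back, have both coordinates in $(\frac14,\frac34)$.

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=5.5]
\draw[gray] (0,0) rectangle (1,1);
\foreach \s/\t in {0.25/0.35,0.45/0.55,0.65/0.75}
  {\draw[thick] (0,\s)--(1,\t); \draw[thick] (\s,0)--(\t,1);}
\foreach \s/\t in {0.35/0.45,0.55/0.65}
  {\draw[dashed] (1,\s)--(0,\t); \draw[dashed] (\s,1)--(\t,0);}
\draw[dashed] (0,0.25)--(0.25,0);
\draw[dashed] (1,0.75)--(0.75,1);
\end{tikzpicture}
\caption{The curve for $a=b=3$, before its crossings are replaced by chains. Segments on the back are dashed.}
\label{gridfig}
\end{center}
\end{figure}

Let $L$ be a large odd integer, to be chosen in Section~\ref{proofsect}. In a small neighborhood of each crossing, front or back, weave the two strands so that they cross $L$ times, with a bigon between consecutive crossings. Keep the slopes positive on the front and negative on the back. We call these $L$ crossings a \textit{chain}, and we call the resulting curve $\Gamma$. We may assume that no two crossings of $\Gamma$ have the same $x$ or the same $y$ coordinate.

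The function $x|_\Gamma$ has $a$ minima on the side $x=0$, has $a$ maxima on the side $x=1$, and is monotone in between. The same holds for $y|_\Gamma$ with $b$ in place of $a$.

Let $\nu$ be a thin regular neighborhood of $\Gamma$, divided into a \textit{crossing disk} around each crossing and a \textit{band} along each edge. A band is foliated by arcs transverse to its edge, which we call \textit{cross-cuts}. Lift $\Gamma$ to a knot $K\subset\nu\times S^1$ such that, over each crossing disk, the two strands have constant $S^1$ coordinates $1$ and $-1$. Let $X$ be the complement in $\nu\times S^1$ of a thin open tube $\eta(K)$.

There is one torus in $\partial X$ for each face of $\Gamma$, and one for $K$. Fill each face torus along a slope that meets the $S^1$ fiber once. This extends $\nu\times S^1$ to a circle bundle $\pi:E\to S^2$. Fill $\partial\eta(K)$ with a solid torus $T_K$ along a slope other than the meridian. The result is a closed manifold $M$, obtained from $E$ by surgery on $K$.

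For $Z\subset S^2$, we write $\widehat Z=\pi^{-1}(Z)\setminus\eta(K)\subset M$ and say that this set lies \textit{over} $Z$. Over a cross-cut lies a pair of pants, and over a band lies the product of a pair of pants with an interval.

\section{Stabilizing the two splittings}
\label{uppersect}

A collection of arcs in a solid torus is \textit{trivial} if the arcs are simultaneously parallel into the boundary.

\begin{Lem}
\label{disklem}
Let $\Delta\subset S^2$ be a disk that contains no crossings and meets $\Gamma$ in $m\geq1$ arcs. Suppose that $K$ meets the solid torus over the complementary disk in trivial arcs. Then $\partial\widehat\Delta$ is a Heegaard surface for $M$ of genus $m+1$.
\end{Lem}

\begin{proof}
The arcs of $K$ over $\Delta$ have disjoint embedded projections, so they are trivial. Hence $\widehat\Delta$ is a handlebody of genus $m+1$.

The other side is $U\cup T_K$, where $U$ is the exterior of $m$ trivial arcs in a solid torus. Now $U$ consists of one solid torus joined by 1-handles to $m$ others, each of which meets $T_K$ in a longitudinal annulus. Attaching these $m$ solid tori to $T_K$ leaves it a solid torus. So $U\cup T_K$ consists of two solid tori joined by $m$ 1-handles, and is a handlebody.
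\end{proof}

Define disks $\Delta_x=\{x\leq\frac15\}$, $\Delta_y=\{y\leq\frac15\}$ and $\Delta_0=\Delta_x\cup\Delta_y$. Let $\Sigma_x,\Sigma_y,\Sigma_0$ be the boundaries of $\widehat\Delta_x,\widehat\Delta_y,\widehat\Delta_0$.

\begin{Lem}
\label{upperlem}
The surfaces $\Sigma_x$ and $\Sigma_y$ are Heegaard surfaces of genus $p$ and $q$, and $\Sigma_0$ is a common stabilization of genus $p+q-2$.
\end{Lem}

\begin{proof}
The disk $\Delta_x$ meets $\Gamma$ in $a$ arcs. The level circles of $x$ sweep out the complementary disk, and $x$ has a single maximum and no other critical point on each arc of $\Gamma$ there. Thus $K$ is in bridge position with respect to the torus $\pi^{-1}(\partial\Delta_x)$. By Lemma~\ref{disklem}, $\Sigma_x$ is a Heegaard surface of genus $a+1=p$. The argument for $\Sigma_y$ is the same.

For $\Sigma_0$, use the function $h=\min\{x,y\}$. Its level circles sweep from $\partial\Delta_0$ to the corner $(1,1)$. The minima of $h|_\Gamma$ are the $a+b$ points on the sides $x=0$ and $y=0$. There is one maximum on each back segment, where it crosses the diagonal. The maximum on the segment from $(0,y_1)$ to $(x_1,0)$ has height $\frac18$, and all the others are higher than $\frac14$. Therefore $\Delta_0$ meets $\Gamma$ in $a+b-1$ arcs, and each arc outside $\Delta_0$ has a single maximum. By Lemma~\ref{disklem}, $\Sigma_0$ is a Heegaard surface of genus $a+b=p+q-2$.

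Shrink $\Delta_x$ slightly into the interior of $\Delta_0$. The annulus between the two disks contains no crossings. It meets $\Gamma$ in $2a$ spanning arcs and $b-1$ arcs with both ends on $\partial\Delta_0$. So $\widehat\Delta_0$ is obtained from $\widehat\Delta_x$ by adding a collar and $b-1$ 1-handles, and a spine of $\widehat\Delta_x$ extends to a spine of $\widehat\Delta_0$.

When a spine of a handlebody of one splitting is contained in a spine of a handlebody of another, the second splitting is a stabilization of the first; see Lei~\cite{lei} or~\cite[Lemma 2]{j:upper}. Thus $\Sigma_0$ is a stabilization of $\Sigma_x$, and by symmetry of $\Sigma_y$.
\end{proof}

\section{Blocks and areas}
\label{blocksect}

The piece of $X$ over a crossing disk is preserved by the reflection of $S^1$ that fixes $\pm1$. Each half is a truncated octahedron, whose six vertices correspond to the two strands of $K$ and the four faces of $\Gamma$ at the crossing. The piece is the double of this octahedron along four alternate faces. Making the octahedron regular and ideal gives the piece a hyperbolic metric in which its four pairs of pants are totally geodesic; this is the block of~\cite[Proposition 3.33]{ct}.

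Collapsing the product over each band does not change $X$, and every homeomorphism between thrice-punctured spheres is isotopic to an isometry. So the interior of $X$ has a complete hyperbolic metric of finite volume, made of one such piece for each crossing.

Truncate all the octahedra by equal small horoballs and identify $X$ with the result. We take the horoballs small enough that $\partial X$ has an embedded horospherical collar of width one. Let $X_0$ be the complement of this collar. A \textit{block} is the interior of the intersection of $X_0$ with one of the doubled octahedra. The blocks are disjoint open handlebodies, all isometric to one model that is independent of $p,q$ and $L$. They are simultaneously isotopic to the interiors of the pieces over the crossing disks.

From now on we assume that all the filling slopes are so long that $M$ is hyperbolic, by Thurston's Dehn surgery theorem~\cite{thurston}, and that they have length greater than $4\pi$ on $\partial X$. This excludes finitely many slopes on each torus.

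We will not use the hyperbolic metric of $M$. Instead we use the metric from the Gromov--Thurston $2\pi$ theorem, as constructed in~\cite[Theorem 2.1]{fkp}. It extends the metric on $X$ and has all sectional curvatures at most $-\frac14$. On each solid torus of $M\setminus\operatorname{int}X_0$ it has the form
$$dr^2+f_1(r)^2d\mu^2+f_2(r)^2d\lambda^2,\qquad 0\leq r\leq R,$$
where $f_i'(0)\geq0$ and $f_i''\geq f_i/4$. The collar is $R-1\leq r\leq R$, and there each $f_i$ is a multiple of $e^r$. Maps of surfaces will always be smooth, and area is counted with multiplicity.

Identify all the crossing disks with one model. For each of its four pairs of adjacent bands, fix a family of curves that sweeps across the disk from the last cross-cuts of these two bands to the first cross-cuts of the other two. We call the surfaces over these curves \textit{standard}.

\begin{Lem}
\label{squeezelem}
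There are a smooth map $\kappa:M\to M$ homotopic to the identity and a universal constant $C$ with the following properties.
\begin{enumerate}
\item The preimage of each block lies over its crossing disk.
\item Suppose the part of a surface in the interior of $X$ consists, with multiplicity, of at most one standard surface and at most $m$ subsets of pairs of pants over cross-cuts. Then its image under $\kappa$ has area at most $C(m+1)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\kappa_0$ be the map that collapses the products over the bands. It takes the piece over each crossing disk onto its truncated doubled octahedron by a fixed model map. It takes the pair of pants over each cross-cut diffeomorphically onto a totally geodesic one, of area less than $2\pi$. It preserves each filling solid torus. The images of the standard surfaces have universally bounded area, by compactness.

It remains to remove the area inside the filling solid tori. The inequalities for $f_i$ imply that $f_i(r)/\cosh(r/2)$ is nondecreasing. Hence
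$$f_i(s)\leq 2e^{(s-R)/2}f_i(R)\qquad\text{for }0\leq s\leq R.$$
Choose a smooth nondecreasing function $s(r)$ that vanishes for $r\leq R-1$, equals $r$ near $R$, and satisfies $s'e^{(s-R)/2}\leq 3$. This is possible because $2e^{(s-R)/2}$ only has to increase by less than $2$ over an interval of length one.

Define $\kappa_1$ to be the identity on $X_0$ and $(r,\mu,\lambda)\mapsto(s(r),\mu,\lambda)$ elsewhere. It sends each filling solid torus, including its boundary, to its core. On the collar it stretches the radial direction by $s'$ and the other two directions by at most $2e\cdot e^{(s-R)/2}$. So it multiplies areas by at most $\max\{6e,4e^2\}<30$. Take $\kappa=\kappa_1\circ\kappa_0$.
\end{proof}

\section{Labeling the blocks}
\label{labelsect}

Let $(\Sigma,H^-,H^+)$ be a genus $k$ Heegaard splitting of $M$, and let $\F$ be the space of smooth maps $\Sigma\to M$ homotopic to the inclusion. Every $\phi\in\F$ extends over $H^-$. For $w\notin\phi(\Sigma)$, let $n_\phi(w)$ be the local degree of such an extension at $w$. Since $M$ is aspherical, any two extensions are homotopic relative to $\Sigma$, so $n_\phi(w)$ is well defined. It is locally constant in the pair $(\phi,w)$. Along a path it changes by the algebraic intersection number of the path with $\phi$.

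We will compute it using two observations:
\begin{itemize}
\item[($-$)] If $\phi$ extends to a map of $H^-$ that misses $w$, then $n_\phi(w)=0$.
\item[($+$)] If $\phi$ extends to a map of $H^+$ that misses $w$ and is homotopic to the inclusion, then $n_\phi(w)=1$.
\end{itemize}
The first is immediate. For the second, extend the homotopy over $M$. This gives a degree one map $M\to M$ for which the whole preimage of $w$ lies in $H^-$.

\begin{Def}
A block \textit{has label $1$} for $\phi$ if it has a spine disjoint from $\phi(\Sigma)$ on which $n_\phi\geq1$. It \textit{has label $0$} if it has a spine disjoint from $\phi(\Sigma)$ on which $n_\phi\leq0$. A chain has a label if one of its blocks does.
\end{Def}

A block may have both labels or neither. Having a given label is an open condition on $\phi$ in the $C^0$ topology.

\begin{Lem}
\label{smalllem}
There is a universal $\delta>0$ such that every block in which $\phi$ has area less than $\delta$ has a label.
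\end{Lem}

\begin{proof}
Embed the model block in $\mathbf R^3$ and choose a polygonal spine $G$. Choose $\epsilon>0$ such that the translates $G+v$ with $|v|\leq\epsilon$ are all spines, contained in a compact subset $B$ of the block. If $G+v$ meets $\phi(\Sigma)$, then $v$ is in the image of the map
$$\phi^{-1}(B)\times G\to\mathbf R^3,\qquad (u,w)\mapsto\phi(u)-w .$$
The volume of this image is at most the length of $G$ times the Euclidean area of $\phi$ in $B$. The Euclidean and hyperbolic metrics are comparable on $B$. So if $\delta$ is small enough, some translate misses $\phi(\Sigma)$, and $n_\phi$ is constant on it.
\end{proof}

\begin{Lem}
\label{eulerlem}
Let $\phi\in\F$. Select at least one labeled block from each chain, and select one label of each selected block. Travel once around $\Gamma$, reading the selected labels as their crossings are passed. Then the label changes at most $2k-2$ times.
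\end{Lem}

\begin{proof}
Cut the chains into subchains, each made of consecutive crossings and containing exactly one selected block. Enclose the subchains in disjoint rectangles $Q_v\subset S^2$, each traversed from one end to the other by two strands of $\Gamma$. Over $Q_v$ the knot is a 2-string braid in a thickened annulus, so $\widehat Q_v$ is the product of a four-holed sphere with an interval.

The piece over any one crossing of the subchain is isotopic to the product over a subinterval. Thus, after an ambient isotopy, the spines that witness the selected labels are spines of the handlebodies $\widehat Q_v$. A homotopy in the complement of these spines pushes $\phi$ into $Y=M\setminus\bigcup\widehat Q_v$. Now $n_\phi$ has a constant value $n_v$ on $\widehat Q_v$, which is at least $1$ or at most $0$ according to the selected label.

Contract each $Q_v$ to a vertex $v$, turning $\Gamma$ into a smaller four-valent graph. The closure of $Y$ is the union of a product $P_e\times I$ for each edge $e$ of this graph, where $P_e$ is a pair of pants, and some solid tori. The solid tori are $T_K$ and those over the faces. These pieces are aspherical. They meet along the annuli $\partial P_e\times I$, which are $\pi_1$-injective in the pieces on both sides.

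Homotope $\phi$ in $Y$ to be transverse to the annuli, with as few curves in their preimage as possible. None of these curves bounds a disk in $\Sigma$, since an innermost such disk could be homotoped across its annulus. So the curves cut $\Sigma$ into subsurfaces $S$ with $\chi(S)\leq0$.

If $S$ maps to $P_e\times I$, then projection gives a map $(S,\partial S)\to(P_e,\partial P_e)$, of some degree $d_S$. If $S$ is closed then $d_S=0$. Otherwise, doubling gives a map of degree $d_S$ from a closed surface of Euler characteristic $2\chi(S)$ to a closed surface of genus two. By Kneser's inequality~\cite{kneser}, a map $S_1\to S_2$ of degree $d\neq0$ between closed oriented surfaces of positive genus satisfies $|\chi(S_1)|\geq|d|\,|\chi(S_2)|$. Hence $|d_S|\leq-\chi(S)$.

Let $e$ join $v$ to $v'$. The sum of the degrees $d_S$ over $P_e$ is the intersection number of $\phi$ with an arc $\{\mathrm{pt}\}\times I$, so it equals $\pm(n_v-n_{v'})$. Therefore
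$$\sum_{e=vv'}|n_v-n_{v'}|\leq-\chi(\Sigma)=2k-2 .$$
The curve $\Gamma$ runs along each edge once, and each change of label contributes at least one to this sum.
\end{proof}

\section{Counting label changes}
\label{countsect}

For a word $w$ in the letters $0$ and $1$, let $\ch(w)$ be the number of places where consecutive letters differ. Write $[s\neq t]$ for $1$ if $s\neq t$ and $0$ otherwise.

\begin{Lem}
\label{wordlem}
Let $w_{ij}$, for $1\leq i\leq a$ and $1\leq j\leq b$, be nonempty words in $0$ and $1$. Put
$$W=(w_{11}\cdots w_{1b})\cdots(w_{a1}\cdots w_{ab}),\qquad V_j=w_{1j}\cdots w_{aj},\qquad V=V_1\cdots V_b .$$
Suppose that every $V_j$ contains both letters. Suppose also that there are indices $r,s$ such that every $w_{ir}$ contains $0$ and every $w_{is}$ contains $1$. Then
$$\ch(W)+\ch(V)\geq 2a+2b-3 .$$
\end{Lem}

\begin{proof}
Let $d_j$ and $u_j$ be the first and last letters of $V_j$. So $d_j$ begins $w_{1j}$ and $u_j$ ends $w_{aj}$. Let $W'$ be the part of $W$ from the first letter of $w_{1r}$ to the last letter of $w_{ar}$. The letters $d_1,\dots,d_r$ occur in $W$ in this order, the last being the first letter of $W'$. The letters $u_r,\dots,u_b$ also occur in order, the first being the last letter of $W'$. Hence
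\begin{align*}
\ch(W)&\geq\sum_{j<r}[d_j\neq d_{j+1}]+\ch(W')+\sum_{r\leq j<b}[u_j\neq u_{j+1}],\\
\ch(V)&=\sum_{j\leq b}\ch(V_j)+\sum_{j<b}[u_j\neq d_{j+1}].
\end{align*}

A cyclic word that contains both letters has at least two changes. Applying this to the cyclic words $V_jd_{j+1}$ and $u_jV_{j+1}$ gives
\begin{align*}
\ch(V_j)+[u_j\neq d_{j+1}]+[d_j\neq d_{j+1}]&\geq2,\\
\ch(V_{j+1})+[u_j\neq d_{j+1}]+[u_j\neq u_{j+1}]&\geq2 .
\end{align*}
Use the first inequality for $j<r$ and the second for $r\leq j<b$. Adding them up, we find
$$\ch(W)+\ch(V)\geq 2(b-1)+\ch(V_r)+\ch(W').$$

If $s\neq r$, then some $w_{i's}$ lies between $w_{ir}$ and $w_{i+1,r}$ in $W'$, for each $i<a$. So $\ch(W')\geq2(a-1)$, while $\ch(V_r)\geq1$. If $s=r$, then each $w_{ir}$ contains a change, so $\ch(W')$ and $\ch(V_r)$ are both at least $a$. In either case the lemma follows.
\end{proof}

\begin{Def}
A map $\phi\in\F$ is \textit{admissible} if every chain contains at least two labeled blocks. A row or column \textit{admits} a label if all of its chains have that label, and \textit{omits} the label if none of them does.
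\end{Def}

\begin{Lem}
\label{genuslem}
Let $\phi\in\F$ be admissible. Suppose that some column admits $0$, some column admits $1$, and no column omits either label. Then $k\geq a+b$.
\end{Lem}

\begin{proof}
From each front chain that has both labels, select two distinct blocks and give them different labels. This is possible: if one block has both labels, take any other labeled block and give the first the opposite label. From every other chain, select one labeled block.

Let $w_{ij}$ be the word formed by the selected labels in the chain where row $i$ meets column $j$, in order of increasing $x$. These words satisfy the hypotheses of Lemma~\ref{wordlem}. As we travel around $\Gamma$, the labels on the front spell $W$ followed by the reverse of $V$. Inserting the labels from the back cannot lower the number of changes. By Lemmas~\ref{eulerlem} and~\ref{wordlem}, $2k-2\geq2a+2b-3$. Since $k$ is an integer, $k\geq a+b$.
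\end{proof}

\section{Homotopies of sweep-outs}
\label{homotopysect}

If $\Sigma$ is a stabilization of both $\Sigma_x$ and $\Sigma_y$, the two sweep-outs can be joined at their ends to form a loop in $\F$.

\begin{Lem}
\label{looplem}
There is a constant $A_1$, depending only on $p$ and $q$, with the following property. If $\Sigma$ is a common stabilization of $\Sigma_x$ and $\Sigma_y$, then there is a piecewise smooth loop in $\F$, made of maps of area at most $A_1$, that is the union of four consecutive arcs such that:
\begin{enumerate}
\item on the first arc, no block has label $1$;
\item at each point of the second arc, some column omits a label;
\item on the third arc, no block has label $0$;
\item at each point of the fourth arc, some row omits a label.
\end{enumerate}
\end{Lem}

\begin{proof}
We begin with the second arc. For $\frac15\leq t\leq\frac45$, let $U_t$ be the submanifold over $\{x\leq t\}$ and let $U_t'$ be the closure of its complement. The tori over the circles $x=t$ are transverse to $K$, so these splittings are all isotopic to $\Sigma_x$. Adjust the circles near $\nu$ so that each meets the bands in at most $2a$ cross-cuts and meets at most one crossing disk, doing so in one of the curves fixed in Section~\ref{blocksect}. The rest of $\partial U_t$ lies in the filling solid tori or on their boundaries.

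Since $\Sigma$ is a stabilization of $\Sigma_x$, we can collapse a ball containing the extra handles and follow this by ambient isotopies. This gives a family of maps $\rho_t:M\to M$ homotopic to the identity. Each is one-to-one off the ball, takes $\Sigma$ onto $\partial U_t$, and takes $H^-,H^+$ onto $U_t,U_t'$ in some order. The second arc consists of the maps $\kappa\circ\rho_t|_\Sigma$. By Lemma~\ref{squeezelem}, they have area at most $C(2a+1)$.

The crossing disks of column $j$ lie in the strip $x_{2j-1}<x<x_{2j}$, and there are at least two columns. So for each $t$, all the crossing disks of some column lie on one side of the circle $x=t$. By Lemma~\ref{squeezelem}(1) and observations $(-)$ and $(+)$, this column omits a label.

The fourth arc is defined in the same way using $y$, and at each of its points some row omits a label. Each of these two arcs has an \textit{$H^-$ end}, at which $H^-$ is mapped to the handlebody that contains no crossing disks, and an \textit{$H^+$ end}, at which $H^+$ is. We will join the two $H^-$ ends, and then the two $H^+$ ends. It does not matter whether the $H^-$ ends occur at $t=\frac15$ or at $t=\frac45$.

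Call a smooth map \textit{thin} if its differential has rank at most one everywhere. We first shrink the end handlebodies to thin maps. The handlebody $U_{1/5}$ is $F\times I$, where $F$ is the annulus with $a$ holes over the side $x=0$. The handlebody $U'_{4/5}$ is $(F\times I)\cup T_K$, where now $F$ lies over the side $x=1$. In each case, deform the handlebody within itself in three steps:
\begin{itemize}
\item shrink the factor $I$ to a point, extending the deformation over $T_K$ if it is present;
\item push the two outer boundary circles of $F$ inward, through embeddings until the last moment, collapsing $F$ to a graph that contains the boundaries of the holes;
\item if $T_K$ is present, collapse the union of $T_K$ and this graph to a graph.
\end{itemize}
Throughout, the boundary of the handlebody meets the interior of $X$ in at most $2a$ subsets of pairs of pants over cross-cuts, up to a set of zero area. So after composing with $\kappa$, the area bound persists and the image of the handlebody misses every block. Do the same at the ends of the fourth arc.

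We now have two thin maps $\Phi_0,\Phi_1:H^-\to M$, both homotopic to the inclusion. They are homotopic through thin maps. Indeed, let $\theta_\tau:H^-\to H^-$ be a smooth homotopy from the identity $\theta_0$ to a thin map $\theta_1$ onto a spine, and let $\Phi_\tau$ be any smooth homotopy from $\Phi_0$ to $\Phi_1$. Then the maps $\Phi_0\theta_\tau$, $\Phi_\tau\theta_1$ and $\Phi_1\theta_\tau$ are all thin.

Restricting the shrinking maps and the thin maps to $\Sigma$ gives the first arc. A thin map has zero area on $\Sigma$, and its image has measure zero in $M$. So by observation $(-)$, no block has label $1$ anywhere on this arc. The third arc is constructed in the same way from $H^+$, and by observation $(+)$ no block has label $0$ on it.
\end{proof}

The next lemma is a form of the harmonic map argument of Hass, Thompson and Thurston~\cite[Section 5]{htt}.

\begin{Lem}
\label{filllem}
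Every piecewise smooth loop in $\F$ whose maps have area at most $A_1$ extends to a disk in $\F$, continuous in the $C^0$ topology, whose maps have area at most $\max\{A_1+1,\,16\pi(k-1)\}$.
\end{Lem}

\begin{proof}
The inclusion of $\Sigma$ is surjective on fundamental groups, and $M$ has curvature at most $-\frac14$. So for each Riemannian metric $\sigma$ on $\Sigma$ there is a unique harmonic map $u_\sigma\in\F$, and it minimizes energy in $\F$~\cite{es,hartman}. It depends continuously on $\sigma$~\cite{el}. By the Gauss--Bonnet theorem its area is at most $16\pi(k-1)$; see~\cite[Section 5]{htt}.

The center of $\pi_1(M)$ is trivial. Hence each map in $\F$ has a unique lift to the universal covers that is equivariant for the homomorphism induced by the inclusion. Joining corresponding points of two lifts by geodesics gives a homotopy between any two maps in $\F$, which depends continuously on them. Since the curvature is negative, energy is convex along this homotopy.

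Let $\phi_z$, $z\in S^1$, be the loop. Let $\sigma_z$ be the pullback of the metric of $M$ by $\phi_z$, plus a small multiple of a fixed metric on $\Sigma$. We can take the multiple so small that each $\sigma_z$ has area at most $A_1+1$. The map $\phi_z$ is 1-Lipschitz for $\sigma_z$, so its energy $\frac12\int|d\phi_z|^2$ is at most $A_1+1$. By convexity, the same bound holds along the geodesic homotopy from $\phi_z$ to $u_{\sigma_z}$. Area is at most energy, so these homotopies form an annulus of maps of area at most $A_1+1$.

Finally, the space of metrics on $\Sigma$ is convex, so the loop $\sigma_z$ bounds a disk of metrics. Their harmonic maps cap off the annulus.
\end{proof}

\section{The Proof of Theorem~\ref{mainthm}}
\label{proofsect}

Let $A=\max\{A_1+1,\,16\pi(p+q)\}$. This number and the constant $\delta$ of Lemma~\ref{smalllem} depend neither on $L$ nor on the filling slopes. Choose an odd integer $L\geq A/\delta+2$, and then choose slopes as long as required in Section~\ref{blocksect}.

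\begin{proof}[Proof of Theorem~\ref{mainthm}]
The manifold $M$ is closed and hyperbolic. By Lemma~\ref{upperlem}, it has Heegaard surfaces $\Sigma_x$ and $\Sigma_y$ of genus $p$ and $q$ whose stable genus $k$ is at most $p+q-2$. Let $\Sigma$ be a common stabilization of genus $k$.

By Lemma~\ref{filllem}, the loop of Lemma~\ref{looplem} bounds a disk $D$ of maps of area at most $A$. Each such map has area $\delta$ or more in at most $A/\delta$ blocks. By Lemma~\ref{smalllem} and the choice of $L$, every map in $D$ is therefore admissible.

For $i=0,1$, let $O_i\subset D$ be the set where some column admits $i$, and let $C_i\subset D$ be the set where some column omits $1-i$. Then $O_i$ is open and $C_i$ is closed. Since every chain has a label, $C_i\subset O_i$. Choose continuous functions $\psi_i:D\to[-1,1]$ equal to $1$ on $C_i$ and to $-1$ outside $O_i$.

Consider $\psi=(\psi_0,\psi_1)$ on the four arcs of $\partial D$.
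\begin{itemize}
\item On the first arc $\psi=(1,-1)$, and on the third arc $\psi=(-1,1)$.
\item On the second arc some column omits a label, so one coordinate of $\psi$ is $1$.
\item On the fourth arc some row omits a label. Every column shares a chain with this row, so no column admits that label, and one coordinate of $\psi$ is $-1$.
\end{itemize}
Thus $\psi$ sends the second arc into the top and right sides of the square $[-1,1]^2$, and the fourth arc into the bottom and left sides. It follows that $\psi$ maps $\partial D$ to the boundary of the square with degree $\pm1$. So $\psi$ vanishes at some point of $D$.

This point lies in $O_0\cap O_1$ and in neither $C_0$ nor $C_1$. The corresponding map satisfies the hypotheses of Lemma~\ref{genuslem}, so $k\geq a+b=p+q-2$. Hence the stable genus is exactly $p+q-2$.

For the last statement, write the slope on the torus of a face as the boundary of the face plus an integer multiple of the fiber. Up to sign, the Euler number of $E$ is the sum of these integers. There is more than one face, so we can make all the integers large in absolute value while their sum is $1$. Then $E$ is $S^3$. Filling $K$ along the slope $1/m$, with $m$ large, makes $M$ an integral homology sphere.
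\end{proof}

\end{document}
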